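\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}

\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{subsec}[equation]{}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\vk}{\varkappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\kbar}{{\bar k}}
\newcommand{\Gbar}{{\overline G}}
\newcommand{\Aut}{{\rm Aut}}
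\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Nm}{{\rm Nm}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\Sym}{{\rm Sym}}

\title[Rational points on derived equivalent K3 surfaces]
{Existence of rational points on derived equivalent K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $X$ and $Y$ be K3 surfaces that are derived equivalent over a field $F$.
Hassett and Tschinkel asked whether $Y$ must have an $F$-point when $X$ has one.

We show that the answer is negative.
There are counterexamples of degree 12 over $\Q(t)$, and more generally
over every finitely generated field of characteristic 0 that is not a number field.
They are obtained by twisting the spinor tenfold and deforming a pair of dual linear sections.
We also show that dual linear sections of this variety never give a counterexample over a $p$-adic field.
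\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

\begin{subsec}
Let $F$ be a field of characteristic 0, and let $X$ and $Y$ be smooth projective $F$-varieties.
We call $X$ and $Y$ \emph{derived equivalent over $F$} if there is an $F$-linear exact equivalence
\[ D^b(X)\simeq D^b(Y) \]
of their bounded derived categories of coherent sheaves.
We are concerned with the following question of Hassett and Tschinkel \cite{HT1}.
\end{subsec}

\begin{question}\label{q:HT}
Let $X$ and $Y$ be K3 surfaces, derived equivalent over a field $F$.
Does $X(F)\neq\varnothing$ imply $Y(F)\neq\varnothing$?
\end{question}

\begin{subsec}
There is much evidence for a positive answer.
Hassett and Tschinkel \cite{HT1} proved that $X$ and $Y$ have the same index,
so that $Y$ has a zero-cycle of degree one whenever $X$ has a point.
They obtained a positive answer over $\R$, and over $p$-adic fields under hypotheses on the reduction.
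They also treated many cases over $\C(\!(t)\!)$; see \cite{HT1} and \cite{HT2}.
Over a finite field, derived equivalent K3 surfaces have the same number of points,
by a theorem of Lieblich and Olsson \cite{LO} and of Huybrechts.

Counterexamples are known for neighbouring questions.
Ascher, Dasaratha, Perry, and Zhou \cite{ADPZ} gave one for \emph{twisted} K3 surfaces,
where a rational point is required to split a given Brauer class.
Addington, Antieau, Frei, and Honigs \cite{AAFH} gave examples
among torsors under abelian varieties and among hyperk\"ahler fourfolds.
As far as we know, no counterexample to Question \ref{q:HT} itself has been found over any field.
\end{subsec}

\begin{subsec}\label{ss:admissible}
Let $k$ be a field of characteristic 0, and let $N/k$ be a cyclic field extension of degree 6.
Let $\sigma$ be a generator of $\Gal(N/k)$.
We write $K$ for the quadratic and $L$ for the cubic subextension.
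Consider elements $a\in K^\times$ and $b\in L^\times$ such that
\begin{equation}\label{e:admissible}
a/\sigma(a)\notin \Nm_{N/K}(N^\times)\qquad\text{and}\qquad b/\sigma(b)\notin \Nm_{N/L}(N^\times).
\end{equation}
We say that $k$ is \emph{admissible} if such $N$, $a$, $b$ exist.
Every number field is admissible; see Lemma \ref{l:admissible}.
\end{subsec}

\begin{theorem}[Theorem \ref{t:main}]\label{t:main'}
Let $F$ be a field having a nontrivial valuation whose residue field is admissible.
Then there exist K3 surfaces $X$ and $Y$ of degree $12$, derived equivalent over $F$, such that
\[X(F)\neq\varnothing\qquad\text{and}\qquad Y(F)=\varnothing.\]
\end{theorem}

This is our main result. It applies to the following fields.

\begin{theorem}[Theorem \ref{t:fg}]\label{t:fg'}
Question \ref{q:HT} has a negative answer over every finitely generated extension of $\Q$
of transcendence degree at least $1$,
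and over every finitely generated extension of $\C$ of transcendence degree at least $3$.
\end{theorem}

\begin{example}
Let $k=\Q$ and $N=\Q(\zeta)$, where $\zeta$ is a primitive 7th root of unity. Set
\[a=\zeta+\zeta^2+\zeta^4,\qquad b=\zeta+\zeta^{-1}.\]
The elements $a$ and $\sigma(a)$ generate the two primes above 2 in $K=\Q(\sqrt{-7})$,
and these primes are inert in $N$. Hence $a/\sigma(a)$ is not a norm from $N$.
The real conjugates of $b$ do not all have the same sign.
Hence $b/\sigma(b)$ is not totally positive, and it is not a norm from $N$ either.
We obtain derived equivalent K3 surfaces $X$ and $Y$ over $\Q(t)$ such that $X$ has a $\Q(t)$-point and $Y$ has none.
Over $\Q(\!(t)\!)$ the points of $X$ are Zariski dense, while $Y$ still has no point; see Corollary \ref{c:dense}.
\end{example}

\begin{subsec}
We describe the method.
The surfaces $X$ and $Y$ are linear sections of the spinor tenfold $\Sigma\subset\PP^{15}$ and of its dual,
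by mutually orthogonal subspaces.
Such sections are derived equivalent by Mukai \cite{Mukai2} and Kuznetsov \cite{Kuz1}.

In Proposition \ref{p:split} we use the theorem of Borovoi \cite{Borovoi} that the effect of an inner twist on an equivariant object
is governed by a single class, namely the image of the twisting cocycle in $H^2$ of the center.
We twist $\Sigma$ by a cocycle with values in $T\rtimes\Z/6\Z$, where $T$ is a two-dimensional torus.
For the group $\Spin_{10}$ the central class vanishes,
and we deduce that neither $\Sigma$ nor the Fourier--Mukai kernel is changed.
However, the twisted coordinates reveal a pair of dual sections, each of which is a union of two toric del Pezzo surfaces of degree 6.
Each of these four surfaces has two central classes of its own, one killed by 2 and one killed by 3.
On one section the components have classes $(0,0)$ and $(Q,B)$, where $Q\ne0$ and $B\neq 0$.
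On the dual section they have classes $(Q,0)$ and $(0,-B)$.
Thus only the first section has a rational point, and this survives a deformation along a valuation.
\end{subsec}

The next theorem shows that no local obstruction at a finite place can distinguish two dual sections over a number field.
It requires no hypothesis on the reduction.

\begin{theorem}[Theorem \ref{t:p-adic}]\label{t:p-adic'}
Let $F$ be a finite extension of $\Q_p$.
Let $X$ be a section of $\Sigma_F$ by a linear subspace $\PP^7_F$, and let $Y$ be the dual section.
Then $X(F)\neq\varnothing$ if and only if $Y(F)\neq\varnothing$.
\end{theorem}

\begin{remark}
We do not decide Question \ref{q:HT} in the special case when $F$ is a number field.
\end{remark}

The paper is organized as follows.
Section \ref{s:pre} collects facts on the spinor variety.
In Section \ref{s:twist} we construct its twisted models, and in Section \ref{s:degenerate} the degenerate sections.
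Theorems \ref{t:main'} and \ref{t:fg'} are proved in Section \ref{s:smooth},
and Theorem \ref{t:p-adic'} in Section \ref{s:p-adic}.

\section{Preliminaries}
\label{s:pre}

\begin{subsec}\label{ss:spinor}
All fields have characteristic 0, and $\PP(E)$ denotes the space of lines in a vector space $E$.
Let $V$ be the split quadratic space of dimension 10 over $\Q$, and set $G=\Spin(V)$.
Let $Z\simeq\mu_4$ be the center of $G$, and set $\Gbar=G/Z$.
Let $S$ be a half-spin representation of $G$.
It has dimension 16, the group $Z$ acts on it faithfully by scalars, and $S^*$ is the other half-spin representation.
We denote the closed $G$-orbits by
\[\Sigma\subset\PP(S)\qquad\text{and}\qquad\Sigma'\subset\PP(S^*).\]
They parametrize the two families of maximal isotropic subspaces of $V$.
Let $C\subset S\smallsetminus\{0\}$ and $C'\subset S^*\smallsetminus\{0\}$ be the punctured cones over them.

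We use the following classical facts, and their analogues for $\Sigma'$;
see Igusa \cite{Igusa}, Mukai \cite{Mukai1}, Kuznetsov \cite{Kuz2}, and, for the automorphism group, Demazure \cite{Demazure}.
\begin{enumerate}
\item[(a)] The variety $\Sigma$ has dimension 10 and degree 12, and $\Aut(\Sigma)=\Gbar$.
Its Picard group is generated by $\sO(1)$. We have $H^0(\Sigma,\sO(1))=S^*$ and $\omega_\Sigma=\sO(-8)$.
\item[(b)] The variety $\Sigma$ is cut out by the ten quadrics given by the equivariant surjection $\Sym^2S\to V$.
It contains no linear space of dimension greater than 4. Its projective dual is $\Sigma'$.
\item[(c)] Over an algebraically closed field, $G$ has three orbits in $S$:
the origin, $C$, and the complement of their union.
\item[(d)] We have $\Sigma=G/P$ and $C=G/H$, where $P$ is parabolic and $H=\SL_5\ltimes R_u(P)$.
The normalizer of $H$ is $P$, and $P/H=\Gm$ acts on $C$ by homotheties.
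\end{enumerate}
By (d), for every field $k$ we have $H^1(k,H)=H^1(k,P)=1$. Hence $G(k)$ is transitive on $C(k)$ and on $\Sigma(k)$.
We fix a point $x\in\Sigma(\Q)$.
\end{subsec}

\begin{subsec}
Let $F$ be a field, and let $W\subset S_F$ be a subspace of dimension 8, with annihilator $W^\perp\subset S_F^*$. We set
\[X_W=\Sigma_F\cap\PP(W),\qquad Y_W=\Sigma'_F\cap \PP(W^\perp).\]
We call $W$ \emph{good} if both intersections are transversal.
In this case $X_W$ and $Y_W$ are K3 surfaces of degree 12, by (a), adjunction, and the Lefschetz theorem.

Let $\sU$ and $\sU'$ be the tautological subbundles of rank 5 of $V\otimes\sO$ on $\Sigma$ and on $\Sigma'$.
The bilinear form on $V$ defines a map $\sU'\to\sU^*$ of vector bundles on $\Sigma\times\Sigma'$.
Let $\sE_W$ be the cokernel of its restriction to $X_W\times Y_W$.
\end{subsec}

\begin{theorem}[Mukai \cite{Mukai2}, Kuznetsov {\cite[Section 6.2]{Kuz1}}]\label{t:Mukai}
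If $W$ is good, then the Fourier--Mukai functor with kernel $\sE_W$
is an equivalence between $D^b(X_W)$ and $D^b(Y_W)$.
\end{theorem}

The references work over an algebraically closed field.
The theorem holds over $F$ because $\sE_W$ is defined over $F$,
and a Fourier--Mukai functor that becomes an equivalence after a field extension is an equivalence;
see Orlov \cite[Lemma 2.12]{Orlov}.

\begin{lemma}\label{l:good}
Let $\Gr_x\simeq\Gr(7,15)$ be the variety of $8$-dimensional subspaces of $S$ containing the line $x$.
Then the good subspaces form a nonempty open subset of $\Gr_x$.
\end{lemma}

\begin{proof}
We may work over an algebraically closed field.
By Bertini's theorem, the good subspaces form a nonempty open subset of $\Gr(8,S)$, and this subset is $G$-stable.
If $W$ is good, then some element of $G$ moves a point of $X_W$ to $x$, and so it moves $W$ into $\Gr_x$.
\end{proof}

\begin{subsec}
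We need coordinates on $S$ in which an automorphism of order 6 is visible.
For vectors $f=(f',f'')$ and $g=(g',g'')$ we write $[f,g]=f'g''-f''g'$,
and we regard $f\otimes g$ as a $2\times2$ matrix.
\end{subsec}

\begin{lemma}\label{l:coordinates}
One can identify $S$ with the space of tuples $(r_0,r_1;z_0,\dots,z_5)$ of vectors in $\Q^2$
in such a way that $\Sigma$ is given by the equations
\begin{gather*}
[z_{i-1},z_{i+1}]=[r_i,z_i]\qquad (i\in\Z/6\Z),\\
r_0\otimes r_1+\sum_{i=0,2,4}z_i\otimes z_{i+3}=0,
\end{gather*}
where the index of $r$ is read modulo $2$.
If $S^*$ is identified with $S$ by the pairing
\begin{equation}\label{e:pairing}
\sum_{j=0}^1[r_j,r'_j]+\sum_{i=0}^5[z_i,z_i'],
\end{equation}
then $\Sigma'$ is given by the same equations.
\end{lemma}

\begin{proof}
Consider the group $\Spin_6\times\Spin_4=\SL_4\times\SL_2\times\SL_2$,
and let $E$, $E_1$, $E_2$ be the standard representations of its three factors. Under this group we have
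\[S=(E\otimes E_1)\oplus(E^*\otimes E_2),\qquad V=\Lambda^2E\oplus(E_1\otimes E_2).\]
Write an element of $S$ as $(f_0,\dots,f_3;g_0,\dots,g_3)$ with $f_i\in E_1$ and $g_i\in E_2$.
The representation $\Sym^2S$ contains $\Lambda^2E$ twice and $E_1\otimes E_2$ once.
By Schur's lemma, the quadrics in \ref{ss:spinor}(b) are
\[\kappa_0\sum_i f_i\otimes g_i\qquad\text{and}\qquad \kappa_1[f_i,f_j]-\kappa_2[g_l,g_m],\]
where $\kappa_0,\kappa_1,\kappa_2\in\Q$ and $(i,j,l,m)$ runs over the even permutations of $(0,1,2,3)$.
We have $\kappa_0\neq0$ by surjectivity, and $\kappa_1\kappa_2\neq0$ because $\Sigma$ contains no $\PP^7$.
After rescaling a basis vector of $E_2$, we may assume that $\kappa_1=\kappa_2$.
We obtain the stated equations by setting
\[(r_0,z_0,z_2,z_4)=(f_0,f_1,f_2,f_3),\qquad (r_1,z_3,z_5,z_1)=(g_0,g_1,g_2,g_3).\]

The same argument shows that $\Sigma'$ has equations of the same shape, with nonzero constants $\kappa_0',\kappa'_1,\kappa'_2$.
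It remains to check that $\kappa'_1=\kappa'_2$.
Let $e_1,e_2$ be the standard basis of $\Q^2$.
Consider the point of $\Sigma$ with $f_0=g_2=e_1$ and $f_1=g_3=e_2$, the other vectors being zero.
The differential of $[f_0,f_1]-[g_2,g_3]$ at this point defines a hyperplane tangent to $\Sigma$, that is, a point of $\Sigma'$.
Its nonzero components are
\[f_0'=e_2,\quad f_1'=-e_1,\quad g_2'=-e_2,\quad g_3'=e_1.\]
Since $[f_0',f_1']=[g_2',g_3']=1$, we have $\kappa_1'=\kappa_2'$.
\end{proof}

\section{Models of the spinor variety}
\label{s:twist}

\begin{subsec}\label{ss:Borovoi}
Let $k$ be a field with algebraic closure $\kbar$.
Let $c\in Z^1(k,\Gbar)$, let $_cG$ be the corresponding inner form of $G_k$, and let
\[\delta\colon H^1(k,\Gbar)\to H^2(k,Z)\]
be the connecting map.
Let $M$ be a quasi-projective $G$-variety over $k$.
The center acts on $M$ through a homomorphism $\vk\colon Z\to\Aut^G(M)$.
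The main theorem of Borovoi \cite{Borovoi} says that
$M_\kbar$ has a $_cG$-equivariant $k$-model if and only if the class
\[\vk_*(\delta[c])\in H^2(k,\Aut^G(M_\kbar))\]
is neutral.
\end{subsec}

\begin{proposition}\label{p:split}
Let $S_1$ be a $k$-vector space, and let $\Sigma_1\subset\PP(S_1)$ be a $k$-subvariety.
Assume that some linear isomorphism $S_{1,\kbar}\to S_\kbar$ takes $\Sigma_{1,\kbar}$ to $\Sigma_\kbar$,
and that $\Sigma_1$ has a $k$-point $x_1$.
Then there is a $k$-linear isomorphism $S_1\to S_k$ taking $\Sigma_1$ to $\Sigma_k$ and $x_1$ to $x$.
\end{proposition}

\begin{proof}
Since $\Aut(\Sigma)=\Gbar$, we have $\Sigma_1\simeq{}_c\Sigma$ for some $c\in Z^1(k,\Gbar)$.
The group $_cG$ acts on $\Sigma_1$. It is semisimple and simply connected,
so the line bundle $\sO(-1)$ on $\Sigma_1$ has a unique linearization, which is therefore defined over $k$.
Thus the punctured cone over $\Sigma_1$ is a $_cG$-equivariant $k$-model of $C_\kbar$.
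By \ref{ss:spinor}(d) we have $\Aut^G(C)=\Gm$, and $\vk$ is the embedding of $\mu_4$ into $\Gm$.
By \ref{ss:Borovoi} we have $\vk_*(\delta[c])=1$.
The map $H^2(k,\mu_4)\to H^2(k,\Gm)$ is injective by Hilbert's Theorem 90, so $\delta[c]=1$.
It follows that $[c]$ lifts to a class $[\tilde c]\in H^1(k,G)$.

The variety $_{\tilde c}(G/P)\simeq\Sigma_1$ has a $k$-point,
so $[\tilde c]$ comes from $H^1(k,P)$; see Serre \cite[I.5.4, Proposition 37]{Serre}.
Since $H^1(k,P)=1$, there is a $k$-isomorphism $\Sigma_1\simeq\Sigma_k$.
By \ref{ss:spinor}(a) it is induced by a linear map.
Composing with an element of $G(k)$, we may assume that it takes $x_1$ to $x$.
\end{proof}

\begin{subsec}\label{ss:twisted}
Let $N\subset\kbar$, $K$, $L$, and $\sigma$ be as in Subsection \ref{ss:admissible}.
For an element $y$ of $N$ or of $N^2$, we write $y_i=\sigma^i(y)$. Consider the 16-dimensional $k$-vector space
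\[S_1=K^2\oplus N^2.\]
The map $(r,z)\mapsto(r_0,r_1;z_0,\dots,z_5)$ identifies $S_1\otimes_kN$ with the space of tuples of Lemma \ref{l:coordinates} over $N$.
The pairing \eqref{e:pairing} comes from the $k$-bilinear pairing
\[\Tr_{K/k}[r,r']+\Tr_{N/k}[z,z']\]
on $S_1$, which we use to identify $S_1^*$ with $S_1$.

Let $\eta\in K^\times L^\times\subset N^\times$. Then
\begin{equation}\label{e:period}
\eta_i\eta_{i+1}=\eta_{i+3}\eta_{i+4}\qquad\text{for all }i.
\end{equation}
Consider the equations
\begin{gather}
[z_{i-1},z_{i+1}]=\eta_i\,[r_i,z_i]\qquad (i\in\Z/6\Z),\label{e:first}\\
r_0\otimes r_1+\sum_{i=0,2,4}\frac{z_i\otimes z_{i+3}}{\eta_{i+1}\eta_{i+2}}=0.\label{e:second}
\end{gather}
The automorphism $\sigma$ shifts all indices by one.
It permutes the equations \eqref{e:first}, and by \eqref{e:period} it takes \eqref{e:second} to its transpose.
Hence these equations define a $k$-subvariety
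\[\Sigma_\eta\subset\PP(S_1).\]
\end{subsec}

\begin{lemma}\label{l:twisted}
There is a linear isomorphism $S_\kbar\to S_{1,\kbar}$ taking $\Sigma$ to $\Sigma_\eta$.
The projective dual of $\Sigma_\eta$ is $\Sigma_{1/\eta}$.
\end{lemma}

\begin{proof}
Define six elements of $N^\times$, indexed by $\Z/6\Z$, by
\[(\lambda(0),\dots,\lambda(5))=(1,\ 1,\ \eta_1,\ \eta_1\eta_2,\ \eta_2\eta_3,\ \eta_0).\]
Using \eqref{e:period}, one checks that for all $i$ we have
\[\lambda(i-1)\lambda(i+1)=\eta_i\lambda(i),\qquad \lambda(i)\lambda(i+3)=\eta_{i+1}\eta_{i+2}.\]
Therefore the linear map that fixes $r_0,r_1$ and multiplies $z_i$ by $\lambda(i)$ takes $\Sigma$ to $\Sigma_\eta$.
Its contragredient multiplies $z_i$ by $\lambda(i)^{-1}$, and by Lemma \ref{l:coordinates} it takes $\Sigma'$ to $\Sigma_{1/\eta}$.
\end{proof}

\begin{remark}
The proof exhibits $\Sigma_\eta$ as the twist of $\Sigma$ by a cocycle with values in $T\rtimes\Z/6\Z$.
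Here $\Z/6\Z$ shifts the indices, and $T\subset\mathbb{G}_m^6$ is the torus given by $\lambda(i-1)\lambda(i+1)=\lambda(i)$.
\end{remark}

\section{Degenerate linear sections}
\label{s:degenerate}

In this section $k$ is an admissible field.
We fix $N$, $a$, $b$ satisfying \eqref{e:admissible}, and we keep the notation of Subsection \ref{ss:twisted}.

\begin{theorem}\label{t:degenerate}
There exists a subspace $W_0\subset S_k$ of dimension $8$ such that $x\in X_{W_0}(k)$ and $Y_{W_0}(k)=\varnothing$.
\end{theorem}

\begin{subsec}
For $\alpha\in K$ we write $\bar\alpha=\sigma(\alpha)$.
By \eqref{e:admissible} we have $a\neq\bar a$, and $b_0,b_1,b_2$ are distinct. Set
\[\gamma=(1,ab)\in N^2,\qquad d=b_1-b_{-1}\in L^\times,\qquad \ve=\bar a\,d\in K^\times L^\times.\]
Then
\begin{equation}\label{e:gamma}
[\gamma_{i-1},\gamma_{i+1}]=\ve_i\ \text{ for all }i,\qquad
\gamma_i\otimes\gamma_{i+3}=\begin{pmatrix}1&\bar a\,b_i\\ a\,b_i&a\bar a\,b_i^2\end{pmatrix}\ \text{ for even }i.
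\end{equation}
Choose $\tau\in K^\times$ with $\bar\tau=-\tau$.
Consider the 8-dimensional $k$-subspace
\[W=k^2\oplus N\gamma\ \subset\ K^2\oplus N^2=S_1.\]
Its annihilator is
\[W^\perp=\tau k^2\oplus N\gamma.\]
\end{subsec}

\begin{lemma}\label{l:point}
The vector $((0,-1),\gamma)\in W$ defines a $k$-point of $\Sigma_\ve$.
\end{lemma}

\begin{proof}
We have $[(0,-1),\gamma_i]=1$, so \eqref{e:first} follows from \eqref{e:gamma}.
To check \eqref{e:second}, set $\varphi(X)=(X-b_0)(X-b_1)(X-b_2)$. Then
\[\ve_{i+1}\ve_{i+2}=a\bar a\,(b_{i+2}-b_i)(b_i-b_{i+1})=-a\bar a\,\varphi'(b_i).\]
As $i$ runs over $0,2,4$, the element $b_i$ runs over the three roots of $\varphi$.
By Lagrange interpolation, the sum $\sum b_i^m/\varphi'(b_i)$ equals 0 for $m=0,1$ and equals 1 for $m=2$.
By \eqref{e:gamma} we obtain
\[\sum_{i=0,2,4}\frac{\gamma_i\otimes\gamma_{i+3}}{\ve_{i+1}\ve_{i+2}}
=-\begin{pmatrix}0&0\\0&1\end{pmatrix}=-(0,-1)\otimes(0,-1).\qedhere\]
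\end{proof}

\begin{lemma}\label{l:norm}
Let $\alpha\in K^\times$ and $\beta\in L^\times$.
Assume that some $y\in N^\times$ satisfies $y_{-1}y_1=\alpha\beta\,y$. Then
\[\alpha/\sigma(\alpha)\in\Nm_{N/K}(N^\times)\qquad\text{and}\qquad\beta/\sigma(\beta)\in\Nm_{N/L}(N^\times).\]
\end{lemma}

\begin{proof}
Set $e=\alpha\beta$. Applying $\sigma^i$, we get $y_{i-1}y_{i+1}=e_iy_i$ for all $i$.
Multiplying two consecutive equations gives $y_iy_{i+3}=e_{i+1}e_{i+2}$. Therefore
\[\Nm_{N/K}(y)=y_0y_2y_4=e_1y_1y_4=e_1e_2e_3=(\alpha/\bar\alpha)\cdot\Nm_{N/K}(\bar\alpha\beta),\]
which proves the first assertion. The second one follows from
\[\Nm_{N/L}(y_{-1})=y_{-1}y_2=e_0e_1=(\beta_0/\beta_1)\cdot\Nm_{N/L}(\alpha\beta_1).\qedhere\]
\end{proof}

\begin{lemma}\label{l:no-point}
The scheme $\Sigma_{1/\ve}\cap\PP(W^\perp)$ has no $k$-point.
\end{lemma}

\begin{proof}
Assume that a nonzero vector
\[r=\tau\,(u,-v),\quad z=y\gamma\qquad(u,v\in k,\ y\in N)\]
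satisfies \eqref{e:first} and \eqref{e:second} with $\eta=1/\ve$.
If $y=0$, then \eqref{e:second} gives $r=0$. Hence $y\in N^\times$.

Set $\Theta=\sum_{i=0,2,4}\ve_{i+1}\ve_{i+2}\,y_iy_{i+3}\,b_i$.
By \eqref{e:gamma}, the two off-diagonal entries of \eqref{e:second} read
\[\tau^2uv+\bar a\,\Theta=0,\qquad \tau^2uv+a\,\Theta=0.\]
Since $a\neq\bar a$, we get $\Theta=0$ and $uv=0$.
On the other hand, $[r,\gamma]=\tau(v+abu)$, so the equation \eqref{e:first} for $i=0$ reads
\[y_{-1}y_1=\tau\,\bar a^{-2}d^{-2}\,(v+abu)\,y.\]
In particular, $u$ and $v$ are not both zero.

Assume that $u=0$. We apply Lemma \ref{l:norm} with $\alpha=v\tau\bar a^{-2}$ and $\beta=d^{-2}$.
We find that $\alpha/\bar\alpha=-(a/\bar a)^2$ is a norm from $N$ to $K$.
All cubes in $K^\times$, including $-1$, are norms.
Hence $a/\bar a$ is a norm, contrary to \eqref{e:admissible}.

Assume that $v=0$. We apply Lemma \ref{l:norm} with $\alpha=u\tau a\bar a^{-2}$ and $\beta=bd^{-2}$.
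All squares in $L^\times$ are norms from $N$.
Hence $b/\sigma(b)$ is a norm, again contrary to \eqref{e:admissible}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:degenerate}]
Let $x_1\in\Sigma_\ve(k)$ be the point of Lemma \ref{l:point}.
By Lemma \ref{l:twisted} and Proposition \ref{p:split},
there is a $k$-linear isomorphism $S_1\to S_k$ taking $\Sigma_\ve$ to $\Sigma_k$ and $x_1$ to $x$.
Let $W_0$ be the image of $W$. Then $x\in X_{W_0}(k)$.
The contragredient isomorphism takes $W^\perp$ to $W_0^\perp$,
and it takes the dual variety $\Sigma_{1/\ve}$ of $\Sigma_\ve$ to $\Sigma'_k$.
By Lemma \ref{l:no-point} we have $Y_{W_0}(k)=\varnothing$.
\end{proof}

\begin{remark}
We explain the geometry behind the computation; this remark is not used in the proofs.
For $e=\alpha\beta\in K^\times L^\times$, the equations
\[y_{i-1}y_{i+1}=e_i\,w\,y_i,\qquad y_iy_{i+3}=e_{i+1}e_{i+2}\,w^2\]
define a del Pezzo surface $D(e)\subset\PP(k\oplus N)$ of degree 6.
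Over $L$ it maps to a conic, and over $K$ it maps to a Severi--Brauer surface.
Their Brauer classes are the central obstructions of \ref{ss:Borovoi} for $\SL_2$ and $\SL_3$,
and they correspond to the two norm conditions in Lemma \ref{l:norm}.
These invariants of sextic del Pezzo surfaces are well known;
see Colliot-Th\'el\`ene, Karpenko, and Merkurjev \cite{CKM}, and Blunk \cite{Blunk}.
Our sections are
\[X_{W_0}=D(1)\cup D(ab),\qquad Y_{W_0}=D(\tau\ve^{-2})\cup D(\tau\ve^{-2}ab).\]
The factor $\tau\ve^{-2}$ does not affect the 2-torsion classes,
but it cancels the class of order 3 on the second component and creates one on the first.
\end{remark}

\section{Smooth linear sections}
\label{s:smooth}

\begin{theorem}\label{t:main}
Let $R$ be a valuation ring with fraction field $F\neq R$, whose residue field $k$ is admissible.
Then there exist K3 surfaces $X$ and $Y$ of degree $12$, derived equivalent over $F$,
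such that $X(F)\neq\varnothing$ and $Y(F)=\varnothing$.
\end{theorem}

\begin{proof}
Since $k$ has characteristic 0, the ring $R$ contains $\Q$.
Its maximal ideal $\mathfrak m$ is nonzero, hence infinite.
Let $W_0\in\Gr_x(k)$ be as in Theorem \ref{t:degenerate}.
It lies in one of the standard charts $\mathbb{A}^{56}_\Q$ of the Grassmannian $\Gr_x$.
The points of $R^{56}$ reducing to $W_0$ form a coset of $\mathfrak m\times\dots\times\mathfrak m$,
and this coset is Zariski dense in $\mathbb{A}^{56}_F$.
By Lemma \ref{l:good}, it contains a point $W_R\in\Gr_x(R)$ whose generic fiber $W\subset S_F$ is good.

Set $X=X_W$ and $Y=Y_W$.
These are K3 surfaces of degree 12, and they are derived equivalent over $F$ by Theorem \ref{t:Mukai}.
We have $x\in X(F)$.
The projective $R$-scheme $\Sigma'_R\cap\PP(W_R^\perp)$ has generic fiber $Y$ and special fiber $Y_{W_0}$.
By the valuative criterion of properness, an $F$-point of $Y$ would specialize to a $k$-point of $Y_{W_0}$.
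Therefore $Y(F)=\varnothing$.
\end{proof}

\begin{corollary}\label{c:dense}
Let $k$ be an admissible field.
Then there exist K3 surfaces $X$ and $Y$, derived equivalent over $k(t)$, such that
$X$ has a $k(t)$-point, the $k(\!(t)\!)$-points of $X$ are Zariski dense, and $Y$ has no $k(\!(t)\!)$-point.
\end{corollary}

\begin{proof}
Take $R=k[t]_{(t)}$ in the proof of Theorem \ref{t:main}.
The specialization argument applies also to $k[\![t]\!]$.
Since $X$ is smooth and has a point, the density follows from the implicit function theorem.
\end{proof}

\begin{lemma}\label{l:admissible}
Let $k$ be a number field, or a finitely generated extension of $\C$ of transcendence degree at least $2$.
Then $k$ is admissible.
\end{lemma}

\begin{proof}
We claim that there are a cyclic extension $N/k$ of degree 6 and discrete valuations $v,v'$ of $k$,
unramified in $N$, whose decomposition groups have orders 3 and 2, respectively.

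If $k$ is a number field, we take $N$ inside $k(\zeta_\ell)$, where $\ell\equiv1\bmod 6$ is a prime unramified in $k$,
and we apply the Chebotarev theorem.
In the second case, let $v$ and $v'$ be given by two distinct prime divisors on a smooth model of $k$.
Their residue fields are function fields of positive dimension,
so they contain elements $h$ and $h'$ that are neither squares nor cubes.
By weak approximation, some $f\in k^\times$ is a unit at $v$ and at $v'$ and has residues $h^2$ and $h'^3$.
Then $N=k(f^{1/6})$ has the required properties. This proves the claim.

The valuation $v$ has two extensions to $K$. They are interchanged by $\sigma$ and are inert in $N$.
Choose $a\in K^\times$ with valuations 1 and 0 at them.
Then $a/\sigma(a)$ has valuation 1 at the first one, whereas the valuation of a norm from $N$ is divisible by 3.
Similarly, $v'$ has three extensions to $L$, all inert in $N$.
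Choose $b\in L^\times$ with valuations $1,0,0$ at them.
Then $b/\sigma(b)$ has valuation 1 at the first one, whereas the valuation of a norm from $N$ is even.
Thus \eqref{e:admissible} holds.
\end{proof}

\begin{theorem}\label{t:fg}
Let $F$ be a finitely generated extension of $\Q$ of transcendence degree at least $1$,
or a finitely generated extension of $\C$ of transcendence degree at least $3$.
Then there exist K3 surfaces $X$ and $Y$, derived equivalent over $F$,
such that $X(F)\neq\varnothing$ and $Y(F)=\varnothing$.
\end{theorem}

\begin{proof}
Write $F$ as the function field of a smooth integral variety over $\Q$ or over $\C$.
Consider the local ring of a closed point in the first case,
and the local ring of a two-dimensional integral subvariety in the second case.
This is a regular local ring of positive dimension, and its residue field $k$ is admissible by Lemma \ref{l:admissible}.
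A regular system of parameters defines a nontrivial valuation of $F$,
with values in a lexicographically ordered group $\Z^n$, whose residue field is $k$.
We conclude by Theorem \ref{t:main}.
\end{proof}

\section{Linear sections over $p$-adic fields}
\label{s:p-adic}

\begin{theorem}\label{t:p-adic}
Let $F$ be a finite extension of $\Q_p$, and let $W\subset S_F$ be any subspace of dimension $8$.
Then $X_W(F)\neq\varnothing$ if and only if $Y_W(F)\neq\varnothing$.
\end{theorem}

\begin{subsec}
Let $\pi$ be a uniformizer of $F$, and let $q$ be the order of the residue field, so that $|\pi|=q^{-1}$.
We fix an additive character of $F$ whose conductor is the ring of integers.
A \emph{distribution} is a linear form on the space of locally constant functions with compact support;
for the basic properties see Bernstein and Zelevinsky \cite[Section 1]{BZ}.
We say that a distribution $\nu$ on an $F$-vector space has \emph{degree} $m$ if
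$\nu(\phi(\,\cdot\,/\lambda))=|\lambda|^m\nu(\phi)$ for all $\lambda\in F^\times$.
For example, a Haar measure on $S_F$ has degree 16, and the Dirac measure at the origin has degree 0.

The group $H$ has no nontrivial algebraic characters, so $C(F)=G(F)/H(F)$ carries an invariant measure $\mu$.
Since $\omega_\Sigma=\sO(-8)$, this measure has degree 8.
It follows that $\mu$ is finite on bounded sets, and we regard it as a distribution on $S_F$.
In the same way we obtain a measure $\mu'$ on $C'(F)\subset S_F^*$.
The next lemma follows a familiar pattern from the theory of prehomogeneous vector spaces.
\end{subsec}

\begin{lemma}\label{l:Fourier}
The Fourier transform of $\mu$ equals $\kappa\mu'$ for some constant $\kappa\neq0$.
\end{lemma}

\begin{proof}
The Fourier transform $\nu$ of $\mu$ is a nonzero $G(F)$-invariant distribution on $S_F^*$ of degree $16-8=8$.
Let $\Omega\subset S_F^*$ be the complement of $C'(F)\cup\{0\}$.
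By \ref{ss:spinor}(c), it is the set of $F$-points of a homogeneous space of $G$.
Hence it is a finite union of open $G(F)$-orbits; see Serre \cite[III.4.4]{Serre}.
An invariant distribution on an orbit is unique up to a scalar.
Therefore $\nu|_\Omega$ is the product of a Haar measure and a function $h$ with finitely many values.
Comparing degrees, we get $h(\lambda s)=|\lambda|^{-8}h(s)$, and so $h=0$.

Thus $\nu$ is a distribution on the closed subset $C'(F)\cup\{0\}$.
Its restriction to the orbit $C'(F)$ equals $\kappa\mu'$ for some $\kappa$.
The difference $\nu-\kappa\mu'$ is a multiple of the Dirac measure and has degree 8, so it vanishes.
Since $\nu\neq0$, we have $\kappa\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:p-adic}]
Choose a lattice $A$ in $W$ and a lattice $B$ in a complement of $W$.
The dual of $A\oplus B$ is $A^\vee\oplus B^\vee$, where $B^\vee$ is a lattice in $W^\perp$.
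For $n\geq0$ set
\[\Lambda_n=A\oplus\pi^nB,\qquad \Lambda'_n=\pi^nA^\vee\oplus B^\vee.\]
We normalize the Haar measure on $S_F^*$ so that $\Lambda_0'$ has volume 1.
Then the Fourier transform of the characteristic function of $\Lambda_n'$
is $q^{-8n}$ times the characteristic function of $\pi^{-n}\Lambda_n$. By Lemma \ref{l:Fourier},
\begin{equation}\label{e:volumes}
\kappa\,\mu'(\Lambda_n')=q^{-8n}\mu(\pi^{-n}\Lambda_n)=\mu(\Lambda_n).
\end{equation}
For $n\geq1$ set
\[D_n=C(F)\cap(\Lambda_n\smallsetminus\pi\Lambda_0),\qquad D_n'=C'(F)\cap(\Lambda'_n\smallsetminus\pi\Lambda'_0).\]
Since $\Lambda_n\cap\pi\Lambda_0=\pi\Lambda_{n-1}$, we have $\mu(D_n)=\mu(\Lambda_n)-q^{-8}\mu(\Lambda_{n-1})$,
and similarly for $D'_n$.
By \eqref{e:volumes} we obtain $\mu(D_n)=\kappa\,\mu'(D_n')$.

The set $D_n$ is compact and open in $C(F)$, so it is nonempty if and only if $\mu(D_n)\neq0$.
The same holds for $D_n'$.
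Hence $D_n$ is nonempty if and only if $D_n'$ is nonempty.
The sets $D_n$ decrease, and their intersection is $C(F)\cap(A\smallsetminus\pi A)$.
By compactness, $X_W$ has an $F$-point if and only if all the sets $D_n$ are nonempty.
Likewise, $Y_W$ has an $F$-point if and only if all the sets $D'_n$ are nonempty.
The theorem follows.
\end{proof}

\end{document}
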